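# The Gaiotto equivalence for GL(M|N) at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\kappa\in\mathbb Q\smallsetminus\mathbb Z$ and all $M\le N$, we prove that the $\kappa$-twisted Gaiotto category is equivalent to the derived category of finite-dimensional representations of Lusztig's quantum supergroup $GL(M|N)$ at $q=e^{\pi i\kappa}$. The main step identifies twisted D-modules on the enhanced nilpotent cone with modules over the $q$-Schur superalgebra.

## 1. Introduction

### The two categories

Put $\mathbf F=\mathbb C((t))$ and $\mathbf O=\mathbb C[[t]]$. Let $\mathbf e_1,\dots,\mathbf e_N$ be the standard basis of $\mathbf F^N$, and let $\mathrm{Gr}$ be the affine Grassmannian of lattices. Write $D_\kappa(\mathrm{Gr})$ for the derived category of D-modules twisted by the $\kappa$-th power of the determinant bundle.

For $0\le m<N$, let $U_m\subset GL_N(\mathbf F)$ consist of the lower unitriangular matrices whose off-diagonal entries vanish in rows $1,\dots,m+1$. Set
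$$H_m=GL_m(\mathbf O)\ltimes U_m,\qquad \psi(u)=\operatorname{Res}\sum_{i>m}u_{i+1,i},\qquad \mathcal C_m=D_\kappa(\mathrm{Gr})^{H_m,\psi}.$$
Call an object *finite* if its $!$-stalks are finite-dimensional and vanish off finitely many orbits. The finite objects form the **Gaiotto category** $\mathcal G_\kappa(m|N)$, the locally compact category of [TY1]. The category $\mathcal G_\kappa(N|N)$ is defined in §8.

A weight $\nu=(\lambda,\theta)\in\mathbb Z^M\times\mathbb Z^N$ is *dominant* if $\lambda$ and $\theta$ are weakly increasing. Let $L_\nu$ be the lattice with basis
$$b_i=t^{\theta_i}(t^{\lambda_i}\mathbf e_i+\mathbf e_{M+1})\quad(i\le M),\qquad b_i=t^{\theta_i}\mathbf e_i\quad(i>M).$$
Only the $H_M$-orbits of the $L_\nu$ with $\nu$ dominant can support objects [TY1, §3.3]. If the orbit does, we call $\nu$ *relevant*. It then carries one irreducible object, with intermediate extension $\mathrm{IC}_\nu$. For $\kappa=0$ all dominant weights are relevant.

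List the coordinates of a weight as
$$\theta_1,\lambda_1,\theta_2,\dots,\lambda_M,\theta_{M+1},\theta_{M+2},\dots,\theta_N.$$
Write $\nu'\le\nu$ if the totals $|\nu'|$ and $|\nu|$ agree and each initial sum of $\nu'$ is at least that of $\nu$. This is the order given by the mixed Borel subgroup of [TY1]. Highest weights refer to this order.

Let $\operatorname{Rep}_qGL(M|N)$ be the category of finite-dimensional weight modules over Lusztig's divided power form of $U_q(\mathfrak{gl}(M|N))$, as defined in [DLZ, §2]. We let the weight determine the parity. Allowing both parities corresponds to using super vector spaces as coefficients, as in [TY1].

### Results

**Theorem A.** *Let $\kappa\in\mathbb Q\smallsetminus\mathbb Z$, $q=e^{\pi i\kappa}$ and $0\le M\le N$. There is a t-exact equivalence*
$$\mathcal G_\kappa(M|N)\simeq D^b(\operatorname{Rep}_qGL(M|N))$$
*taking $\mathrm{IC}_\nu$ to the simple module of highest weight $\nu$.*

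No small orders of $q^2\ne1$ are excluded. The condition $\kappa\notin\mathbb Z$ is needed for $M>0$, because integral twists give a degenerate supergroup instead [BFGT, TY0].

Let $\mathcal N\subset\mathfrak{gl}_d$ be the nilpotent cone. Let $\mathcal A_d$ be the abelian category of coherent $(GL_d,\det^\kappa)$-equivariant D-modules on $\mathfrak{gl}_d\times\mathbb C^d$ supported on $\mathcal N\times\mathbb C^d$. Up to Fourier transform, these are the admissible D-modules of Gan and Ginzburg [GG]. Let $S_q(M|N,d)$ be the $q$-Schur superalgebra.

**Theorem B.** *Let $\kappa\in\mathbb C\smallsetminus\mathbb Z$. For all $M,N$ there is a Serre quotient functor $W:\mathcal A_d\to S_q(M|N,d)\text{-mod}$. It is an equivalence if $M,N\ge d$.*

### Previous results and scope

For generic $q$, Gaiotto's conjecture was proved by Gaitsgory for $M=0$ [G], by Braverman, Finkelberg and Travkin for $M=N-1$ [BFT], and by Travkin and Yang for $0<M<N-1$ [TY1]. The last paper leaves roots of unity open. At roots of unity the following was known.

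* For $M=0$ there is the fundamental local equivalence of Campbell, Dhillon and Raskin [CDR].
* Popkovich [P] matched the simple objects with those of $GL(M|N)$ in positive characteristic.
* Travkin and Yang [TY2] proved an Iwahori analogue, under a condition on $q$. It identifies the subcategory generated by standard objects with category $\mathcal O$ of the mixed quantum supergroup. They also constructed functors from the spherical category to modules over the mixed and small quantum supergroups, and indicated an equivalence with the latter after de-equivariantization. The equivalence for Lusztig's form is their Conjecture 1.1.3.

Theorem A proves that equivalence for $GL(M|N)$. The conjecture as formulated in [TY1] also asks for compatibility with the fusion product, and **I do not prove that compatibility**. The equivalence is given by explicit functors on polynomial representations, but assembling these involves choices.

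The proof of Theorem B adapts ideas from Cherednik algebras: the KZ functor [GGOR], deformation of the parameter [R], and restriction functors [BE]. The modules $Q$ of §2 appear in [BB], and a KZ functor for admissible modules appears in [BNS]. The flag complexes of §4 come from the mirabolic Hall bimodule [FGT]. Section 5 uses row-by-row Fourier transforms as in [Be] and compact approximations as in [Ra].

## 2. Projective objects

In §§2–4, $\kappa\in\mathbb C\smallsetminus\mathbb Z$. Put $G=GL_d$, $V=\mathbb C^d$, and let $\mathfrak h\subset\mathfrak g$ be the diagonal matrices. The $G$-orbits on $\mathcal N\times V$ are indexed by pairs of partitions of total size $d$ [AH]. So $\mathcal A_d$ has finitely many simple objects and consists of regular holonomic modules.

Let $D$ be the ring of differential operators on $\mathfrak g\times V$, with coordinates $(X,v)$ and dual variables $(Y,j)$. Let $Z_X,Z_Y\subset D$ be the algebras of invariant polynomials in $X$ and in $Y=\partial_X$. Let $\Delta\in Z_Y$ be the discriminant. Put
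$$z_i=\operatorname{tr}X^i,\qquad I_n=(z_1^n,\dots,z_d^n)\subset Z_X,\qquad f(X,v)=\det(v,Xv,\dots,X^{d-1}v).$$
Grade $D$ by the Euler operator $\mathrm{eu}$ that scales $X$.

We use the following results of [GG, §1] on the scheme $\mathcal M=\{[X,Y]+vj=0\}$:

* it is a reduced complete intersection;
* $\Delta\neq0$ on a dense subset;
* restriction to diagonal pairs gives $\mathbb C[\mathcal M]^G=\mathbb C[\mathfrak h\times\mathfrak h]^{S_d}$.

The locus in $\mathcal M$ where $X$ is nilpotent is a finite union of conormal bundles, so it has codimension $d$. Hence the $z_i$ form a regular sequence on $\mathcal M$.

Put $R=\mathbb C[[h]]$, $K=\mathbb C((h))$ and $c=\kappa+h$. Let $\mathcal A_R$ be the category of finitely generated, $I_1$-torsion $D\otimes R$-modules that are equivariant with twist $c$. We normalize the twist so that $f^c$ is invariant. The objects killed by $h$ form $\mathcal A_d$, and inverting $h$ gives $\mathcal A_K$.

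For an irrational twist, the category is semisimple with $p(d)$ simple objects, where $p(d)$ counts partitions [BB, §§1.2, 1.6]. Since $\bar K\cong\mathbb C$ as fields, this applies to $\mathcal A_{\bar K}$. In particular $\mathcal A_K$ is semisimple.

Call $\mathcal F\in\mathcal A_R$ *torsion-free* if $h$ acts injectively on $\mathcal F$ and $\Delta$ acts injectively on $\mathcal F/h\mathcal F$.

**Proposition 2.1.**

(a) *$\mathcal A_R$ is equivalent to the category of finitely generated modules over a finite $R$-algebra.*

(b) *Its projective objects are torsion-free.*

(c) *$D^b(\mathcal A_d)$ is the bounded twisted equivariant derived category of $\mathcal N\times V$.*

*Proof.* For a finite-dimensional $G$-module $\sigma$, put $\mathcal F_\sigma=\operatorname{Hom}_G(\sigma,\mathcal F)$. On twisted equivariant modules this functor is represented by $Q=(D\otimes R)\otimes_{U\mathfrak g}\sigma$. Invariant operators act on $Q$ on both sides. Since $\mathcal M$ is a complete intersection, the Chevalley–Eilenberg complex resolves $Q$, and $\operatorname{gr}Q=R\otimes\mathbb C[\mathcal M]\otimes\sigma$ for the order filtration. Letting $Z_Y$ act on the left and $Z_X$ on the right, we obtain:

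1. $h$ acts injectively on $Q$. On $Q/hQ$, the element $\Delta$ acts injectively and $z_1^n,\dots,z_d^n$ is a regular sequence.
2. For each finite-dimensional $G$-module $\rho$, the module $Q_\rho$ is finitely generated over $R\otimes Z_Y\otimes Z_X$.

The quotient $Q_n=Q/QI_n$ lies in $\mathcal A_R$, and $\operatorname{Hom}(Q_n,\mathcal F)$ is the part of $\mathcal F_\sigma$ killed by $I_n$. By (2), the graded pieces of $(Q_n)_\rho$ are finite over $R$. So right multiplication by $\mathrm{eu}$, a degree zero endomorphism of $Q_n$, is integral over $R$. Hensel's lemma gives decompositions
$$Q_n=\bigoplus_{a\in\mathbb C}Q_n[a],\qquad \mathcal F_\sigma=\bigoplus_{a\in\mathbb C}\mathcal F_\sigma[a]$$
according to the eigenvalue of $\mathrm{eu}$ modulo $h$. Each $\mathcal F_\sigma[a]$ is finite over $R$. Indeed, every $\mathcal F$ is a quotient of a module of the form $Q_n$, and there left and right multiplication by $\mathrm{eu}$ differ by the grading.

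If $\mathcal F_\sigma[a]\ne0$, some monomial in the $z_i$ takes one of its elements to a nonzero element killed by $I_1$. So for some integer $k\ge0$, the number $a+k$ is one of the finitely many eigenvalues on $Q_1$. Consequently, for fixed $a$ and large $n$, the ideal $I_n$ kills $\mathcal F_\sigma[a]$ for every $\mathcal F$. Thus $Q_n[a]$ stabilizes to a projective object $P_{\sigma,a}$ representing $\mathcal F\mapsto\mathcal F_\sigma[a]$.

Choose a finite sum $P$ of these objects mapping onto every simple object of $\mathcal A_d$. If $\operatorname{Hom}(P,\mathcal F)=0$, then $\mathcal F=h\mathcal F$, and all $\mathcal F_\sigma[a]$ vanish by Nakayama's lemma. So $P$ is a projective generator, which proves (a).

The module $(P_{\sigma,a})_\rho$ embeds in the $I_1$-adic completion of $Q_\rho$, and likewise modulo $h$. Completion is exact on finitely generated modules, so (1) and (2) give (b).

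For (c), work modulo $h$. By the resolution above, $\operatorname{RHom}(Q,\mathcal F)=\mathcal F_\sigma$ in the equivariant derived category. By (1), $\varinjlim\operatorname{RHom}(Q_n,\mathcal F)$ is the local cohomology of the $I_1$-torsion module $\mathcal F_\sigma$, which lies in degree $0$. So does its summand $\operatorname{RHom}(P_{\sigma,a},\mathcal F)$. This proves (c). ∎

For a composition $\mathbf d$ of $d$, let $G_{\mathbf d}$ be the block diagonal subgroup and $\mathcal A_{\mathbf d,R}$ the corresponding category on $\mathfrak g_{\mathbf d}\times V$. The same proof applies, with one Euler operator per block. External products of projective generators are projective generators.

## 3. The KZ functor

An object of $\mathcal A_R$ killed by a power of $h$ is regular holonomic and monodromic in $X$. Its Fourier transform $\hat{\mathcal F}$ along $\mathfrak g$ is therefore regular holonomic [Br]. We also view it as a perverse sheaf in the variables $(Y,v)$.

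If $\Delta(Y)\ne0$ and $f(Y,v)=0$, then $v$ has zero component in some eigenline of $Y$. Scaling that line fixes $(Y,v)$. Since $\kappa\notin\mathbb Z$, no nonzero twisted equivariant module is supported on such points. The set $\Delta f\ne0$ is a $G$-torsor over $\mathfrak h^{\rm reg}/S_d$, and division by $f(Y,v)^c$ removes the twist there.

So $\hat{\mathcal F}$ descends to a connection $\mathcal F^G[\Delta^{-1}]$ on $\mathfrak h^{\rm reg}/S_d$. Its monodromy, computed modulo each $h^n$, is a representation $\mathrm{KZ}(\mathcal F)$ of the braid group $\mathrm{Br}_d$ over $R$. The functor $\mathrm{KZ}$ is exact and kills exactly the $\Delta$-torsion objects. Let $\mathcal T$ be the projective object representing it, and put $B=\operatorname{End}(\mathcal T)^{\rm op}$.

**Lemma 3.1.**

(a) *The map $R[\mathrm{Br}_d]\to B$ is onto, and $\mathrm{KZ}$ gives an equivalence $\mathcal A_K\simeq B_K\text{-mod}$.*

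(b) *If $P$ is projective and $\mathcal F$ is torsion-free, then $\operatorname{Hom}(P,\mathcal F)\to\operatorname{Hom}_B(\mathrm{KZ}\,P,\mathrm{KZ}\,\mathcal F)$ is bijective.*

*The same holds for $\mathcal A_{\mathbf d,R}$.*

*Proof.* A subobject of a perverse sheaf on an open set extends to a subobject everywhere. So every $\mathrm{Br}_d$-submodule of $\mathrm{KZ}(\mathcal T/h)=B/h$ is a $B$-submodule. Apply this to the submodule generated by $1$. Nakayama's lemma then gives surjectivity.

Suppose $\mathrm{KZ}$ killed a simple summand $S$ of $P_K$, with $P$ projective. Then $(P\cap S)/h$ would be a nonzero $\Delta$-torsion submodule of $P/h$, contradicting Proposition 2.1(b). As $\mathcal A_K$ is semisimple, (a) follows.

The map in (b) is a map of finite free $R$-modules and is bijective over $K$. If $\mathrm{KZ}(\varphi)$ is divisible by $h$, the image of $\varphi$ in $\mathcal F/h$ is $\Delta$-torsion, hence zero. So $\varphi$ is divisible by $h$, and the map is bijective. ∎

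**Lemma 3.2.** *There is an exact $R$-linear functor $\operatorname{Res}:\mathcal A_R\to\mathcal A_{\mathbf d,R}$ that preserves torsion-free objects and corresponds under $\mathrm{KZ}$ to restriction to $\mathrm{Br}_{\mathbf d}$. It has a left adjoint $\operatorname{Ind}$, which preserves projectives.*

*Proof.* First let $\mathcal F$ be killed by a power of $h$. Choose a central $s\in\mathfrak g_{\mathbf d}$ with different eigenvalues on different blocks. Let $\Omega\subset\mathfrak g_{\mathbf d}$ consist of the elements with sufficiently small eigenvalues. Then $G\times^{G_{\mathbf d}}((s+\Omega)\times V)$ is open in $\mathfrak g\times V$. So the shifted restriction of $\hat{\mathcal F}$ to $(s+\Omega)\times V$ is a twisted equivariant perverse sheaf $\mathcal E$.

The singular support of $\hat{\mathcal F}$ lies in $\mathcal M$ and has $X$ nilpotent. That of $\mathcal E$ is obtained by replacing $X$ with its block diagonal part $X'$.

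On $\mathcal M\cap\{Y\in s+\Omega\}$, the matrices $X$ and $X'$ have the same characteristic polynomial. By density it suffices to check this when $Y$ is diagonal with distinct entries $y_a$. Then $v_aj_a=0$, and $X_{ab}=v_aj_b/(y_a-y_b)$ for $a\ne b$. So after reordering the basis, $X$ and $X'$ are triangular with the same diagonal.

Thus $X'$ is nilpotent on the singular support of $\mathcal E$. The description of $\mathbb C[\mathcal M]^G$, applied to each block, gives $\operatorname{tr}(X'(Y-s))=0$ there. Hence $\mathcal E$ is locally constant along rays from $s$. It therefore agrees with its Verdier specialization along $\{s\}\times V$, a monodromic perverse sheaf on $\mathfrak g_{\mathbf d}\times V$. Define $\operatorname{Res}\mathcal F$ as the inverse Fourier transform of this sheaf. It is supported where $X'$ is nilpotent.

On $s+\Omega$, the functions $\Delta$ and $f$ differ from the products of their block versions by invertible functions. These have logarithms, because $\Omega$ is star-shaped. This gives compatibility with $\mathrm{KZ}$. Having no subobject supported on $\Delta=0$ is a local property, so it is preserved too.

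Finally, an exact $R$-linear functor between finite length modules over finite $R$-algebras is tensoring with a bimodule projective over the source algebra. So $\operatorname{Res}$ extends to an exact functor on $\mathcal A_R$ with a left adjoint. Exactness implies that the adjoint preserves projectives. ∎

The set $\{f(X,v)\ne0\}\cong G\times\mathfrak h/S_d$ meets $\mathcal N\times V$ in its open orbit. The fibre on that orbit,
$$\mathcal F\longmapsto\{u\in\mathcal F[f^{-1}]^G: I_1u=0\},$$
is an exact functor. Let $\Gamma^d$ be the projective object representing it.

Fourier transform along $V$, followed by transposition, identifies $\mathcal A_R$ with the category for the twist $-c-1$. It does not change $\mathcal F^G$ or the action of $Z_X$, $Z_Y$ and $\mathrm{eu}$ on it. Let $\Lambda^d\in\mathcal A_R$ correspond to the object $\Gamma^d$ for that twist.

Put $\tau=e^{2\pi ic}$. Let $\mathcal H$ be the Hecke algebra of $S_d$ over $R$, with relations $(T_i-\tau)(T_i+1)=0$.

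**Lemma 3.3.** *Let $T_i$ be the negatives of suitably oriented standard generators of $\mathrm{Br}_d$. The modules $\mathrm{KZ}(\Gamma^d)$ and $\mathrm{KZ}(\Lambda^d)$ have rank one, and $T_i$ acts on them by $\tau$ and $-1$ respectively. Moreover $B=\mathcal H$.*

*Proof.* By semisimplicity, $\Gamma^d_K$ is the $*$-extension of the rank one object on the open orbit. Its invariants are $f^c H^d_{I_1}(Z_X\otimes K)$, which has the graded dimension of $Z_Y$ up to a shift. So $\mathrm{KZ}(\Gamma^d)$ has rank one. Being regular, the connection is generated by $\Delta^a$ for some $a\in R$.

Put $n=d(d-1)/2$. The nonzero section $u=f^c/(z_1\cdots z_d)$ has degree $cn-d(d+1)/2$ in $X$. Fourier transform changes a degree $b$ to $-b-d^2$, so $u$ has degree $-(c+1)n$ in $Y$. After division by $f(Y,v)^c$, its degree is $-(2c+1)n$. Since $\Delta$ has degree $2n$,
$$2n\,(a+c+\tfrac12)\in\mathbb Z.$$
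The section $u$ is killed by $\operatorname{tr}X$, so it is invariant under adding scalars to $Y$. For $d=2$ it is therefore a multiple of a power of $\Delta$, and $a+c+\frac12\in\mathbb Z$.

For $\Lambda^d$, the corresponding section has degree $cn$ in $Y$, hence degree $0$ after division. So its exponent $a'$ satisfies $2na'\in\mathbb Z$, and $a'\in\mathbb Z$ when $d=2$.

This gives the stated scalars for $d=2$. Then $\Gamma^2_K$ and $\Lambda^2_K$ are the two simple objects over $K$. So the quadratic relation holds on $\mathrm{KZ}$ of all projectives, hence of all objects. Restriction to $(1,\dots,1,2,1,\dots,1)$ gives the relation for every $d$. The congruences above then determine the scalars, because $\tau$ is not a root of unity.

Now $\mathcal H\to B$ is onto, $\mathcal H$ is $R$-free, and both algebras become semisimple with $p(d)$ simple modules over $\bar K$. So the map is an isomorphism. ∎

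**Lemma 3.4.** *If $P\in\mathcal A_{\mathbf d,R}$ is projective, then $\mathrm{KZ}(\operatorname{Ind}P)\cong\mathcal H\otimes_{\mathcal H_{\mathbf d}}\mathrm{KZ}(P)$.*

*Proof.* We have $\mathrm{KZ}(\mathcal T)=\mathcal H$, and $\operatorname{Res}\mathcal T$ is torsion-free. Lemma 3.1(b) gives isomorphisms of right $\mathcal H$-modules
$$\operatorname{Hom}_{\mathcal H}(\mathrm{KZ}\operatorname{Ind}P,\mathcal H)=\operatorname{Hom}(P,\operatorname{Res}\mathcal T)=\operatorname{Hom}_{\mathcal H}(\mathcal H\otimes_{\mathcal H_{\mathbf d}}\mathrm{KZ}\,P,\mathcal H).$$
Since $\mathcal H$ is a symmetric $R$-algebra, $\operatorname{Hom}_{\mathcal H}(-,\mathcal H)$ is the $R$-linear dual. Both modules are $R$-free, so dualizing proves the claim. ∎

For $\nu=(\lambda,\theta)\in\mathbb Z_{\ge0}^{M+N}$ with $|\nu|=d$, put
$$P_\nu=\operatorname{Ind}(\Gamma^{\theta_1}\boxtimes\dots\boxtimes\Gamma^{\theta_N}\boxtimes\Lambda^{\lambda_1}\boxtimes\dots\boxtimes\Lambda^{\lambda_M}).$$
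Then $\mathrm{KZ}(P_\nu)$ is a signed permutation module: it is induced from the trivial character on the $\theta$-blocks and the sign character on the $\lambda$-blocks.

The algebra $S_q(M|N,d)$ is the specialization of the endomorphism algebra of the sum of these modules over $\mathbb Z[\upsilon^{\pm1}]$ [DLZ, §3]. The map $\upsilon\mapsto e^{\pi ic}$ to $R$ is flat, so Lemma 3.1(b) gives
$$\operatorname{End}\Big(\bigoplus_\nu P_\nu/h\Big)=S_q(M|N,d).$$
Conventions do not matter here. Standard isomorphisms of Hecke algebras exchange the trivial and sign characters, or replace $\tau$ by $\tau^{-1}$. Self-duality of the modules identifies $S_q$ with its opposite, fixing the weight idempotents.

Hence
$$W(\mathcal F)=\bigoplus_\nu\operatorname{Hom}(P_\nu,\mathcal F)$$
is a Serre quotient functor $\mathcal A_d\to S_q(M|N,d)\text{-mod}$, and the summands are the weight spaces.

## 4. Characters

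Let $\gamma=(\gamma_1,\dots,\gamma_r)$ and $\eta$ be compositions of total size $d$. Consider triples $(V_\bullet,X,v)$, where $V_\bullet$ is an increasing flag whose subquotient dimensions are $\gamma$ followed by $\eta$, and
$$XV_i\subset V_{i-1},\qquad v\in V_r.$$
Let $\mathcal K_{\gamma,\eta}$ be the direct image on $\mathcal N\times V$ of the untwisted constant perverse sheaf on this variety. Write $\chi(\mathcal F)$ for the stalkwise Euler characteristic, and $e_\gamma$ for a product of elementary symmetric polynomials.

**Proposition 4.1.** *As $(\gamma,\eta)$ runs over pairs of partitions, the functions $\chi(\mathcal K_{\gamma,\eta})$ form a basis of the $G$-invariant functions on $\mathcal N\times V$. If $\mathcal F\in\mathcal A_d$ and $\chi(\mathcal F)=\sum c_{\gamma\eta}\,\chi(\mathcal K_{\gamma,\eta})$, then*
$$\operatorname{ch}W(\mathcal F):=\sum_\nu\dim W(\mathcal F)_\nu\,x^\theta y^\lambda=\sum c_{\gamma\eta}\,e_\gamma(x_1,\dots,x_N)\,e_\eta(y_1,\dots,y_M).$$

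*Proof.* To compute $\dim W(\mathcal F)_\nu$, apply $\operatorname{Res}$, take the Fourier transform along $V$ in the $\lambda$-blocks, and take the rank on the open orbit. Restriction and monodromic Fourier transform act on Euler functions by linear operators independent of $\kappa$ [KS, Ch. IX]. So the result is a linear functional of $\chi(\mathcal F)$. We evaluate it by applying the same steps to $\mathcal K_{\gamma,\eta}$.

Fourier transform replaces the condition on $X$ by $YV_i\subset V_i$. For $Y\in s+\Omega$, a stable flag is a direct sum of stable flags in the blocks. Hence $\operatorname{Res}\mathcal K_{\gamma,\eta}$ is the sum of the products $\boxtimes_k\mathcal K_{\gamma^k,\eta^k}$ over all decompositions $\gamma=\sum\gamma^k$, $\eta=\sum\eta^k$ with the prescribed block sizes.

On the open orbit $X$ is regular nilpotent. So there is at most one flag, and all its steps have dimension at most one. In a $\theta$-block $v$ is cyclic, which forces $\eta^k=0$. In a $\lambda$-block the dual vector is cyclic and annihilates $V_r$, which forces $\gamma^k=0$. The remaining decompositions are counted by the coefficient of $x^\theta y^\lambda$ in $e_\gamma(x)e_\eta(y)$.

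For $M,N\ge d$ these polynomials are linearly independent, so the functions $\chi(\mathcal K_{\gamma,\eta})$ are too. Their number is the number of orbits. ∎

A simple object has nonzero Euler function. So $W$ kills no simple object when $M,N\ge d$. This completes the proof of Theorem B.

## 5. Passing to the Gaiotto category

From now on $\kappa$ is rational with denominator $\ell\ge2$. In §§5–7 we assume $M<N$.

For a large compact open subgroup $U'\subset U_m$ normalized by $GL_m(\mathbf O)$, put $e(U')=\dim U'/(U'\cap GL_N(\mathbf O))$. For $x\in\mathrm{Gr}$, the number
$$d_m(x)=\dim(GL_m(\mathbf O)U'x)-e(U')$$
is independent of $U'$ once $U'$ is large. The t-structure on $\mathcal C_m$ is defined by
$$\mathcal F\in\mathcal C_m^{\ge0}\iff i_x^!\mathcal F\text{ lies in degrees }\ge d_m(x)\text{ for all }x.\tag{5.1}$$
Up to a shift on each component, this is the t-structure of [TY1, §3.4]. The finite objects are those generated by the $\mathrm{IC}_\nu$, and their heart $\mathcal P_m$ has finite length and finite-dimensional Hom spaces. Every nonzero object in the heart of $\mathcal C_m$ contains some $\mathrm{IC}_\nu$. These standard facts [TY1, §§3, 5] do not require generic $\kappa$.

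Let $E\cong\mathbf F^m$ be the group of lower unitriangular matrices whose off-diagonal entries lie in row $m+1$. Put $E_n=t^{-n}\mathbf O^m\subset E$ and $H_m^+=H_mE_0$. Let $\mathcal C_m^+\subset\mathcal C_m$ be the full subcategory of $E_0$-equivariant objects.

Each $U_m$-orbit contains exactly one point of the Grassmannian of the Levi subgroup $GL_{m+1}\times\mathbb G_m^{N-m-1}$. So on an $H_m^+$-orbit, both categories consist of equivariant D-modules on a smooth finite-dimensional variety, with the usual t-structure shifted. Gluing over these orbits shows that $\mathcal C_m^+$ inherits the t-structure and that its simple objects stay simple in $\mathcal C_m$. Its finite heart is therefore a Serre subcategory of $\mathcal P_m$.

**Lemma 5.1.** *For $m\ge1$, $!$-averaging over $(E,\psi)$ defines a t-exact functor $J_m:\mathcal C_m^+\to\mathcal C_{m-1}^+$ with a fully faithful right adjoint $J_m^R$. Both functors preserve finite objects.*

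*Proof.* The group $GL_m(\mathbf O)\ltimes E$ acts on $\mathcal D=D_\kappa(\mathrm{Gr})^{U_m,\psi}$. Let $\Pi\subset GL_m(\mathbf O)$ be the stabilizer of $\mathbf e_m$, and $\Pi_n$ its stabilizer modulo $t^n$. Then
$$\mathcal C_m^+=\mathcal D^{GL_m(\mathbf O)E_0},\qquad \mathcal C_{m-1}^+=\mathcal D^{\Pi E,\psi}.$$

Fourier transform spreads $\mathcal D^{E_0}$ over $(E_n/E_0)^*=(\mathbf O/t^n)^m$, equivariantly for $GL_m(\mathbf O)$ [Be]. The character $\psi$ is the point $\mathbf e_m$. Its orbit is the open set of vectors that are nonzero modulo $t$. So for $n\ge1$, the $!$-averaging functor
$$A_n:\mathcal C_m^+\to\mathcal D_n:=\mathcal D^{\Pi_nE_n,\psi}$$
is restriction to this open set. It follows that:

* $A_n$ equals $*$-averaging shifted by $2nm$;
* its right adjoint, $*$-averaging over $GL_m(\mathbf O)/\Pi_n$, is fully faithful;
* its kernel consists of the $E_1$-equivariant objects.

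For D-modules on a finite-dimensional variety, the same description shows that $A_n[-nm]$ is t-exact.

The kernel does not depend on $n$, so the $*$-averaging functors $\mathcal D_{n+1}\to\mathcal D_n$ are equivalences. We have $\mathcal D^\Pi=\varprojlim\mathcal D^{\Pi_n}$, and an object is $(E,\psi)$-equivariant exactly when its $n$-th term lies in $\mathcal D_n$ for every $n$. Thus $\mathcal C_{m-1}^+=\varprojlim\mathcal D_n$. So $J_m=\varinjlim A_n$ has a fully faithful right adjoint, and there is an exact triangle
$$\operatorname{Av}_*^{E_1}\mathcal F\to\mathcal F\to J_m^RJ_m\mathcal F.\tag{5.2}$$

To prove t-exactness, fix $x$. Take $n$ large, and then take $U'$ large and normalized by $GL_m(\mathbf O)E_n$. Put $e=e(U')$ and $Z=GL_m(\mathbf O)E_nU'x$. The nonempty intersections of $Z$ with $H_m$-orbits are single $GL_m(\mathbf O)U'$-orbits, of dimension $d_m+e$. Those with $H_{m-1}$-orbits are single $GL_{m-1}(\mathbf O)E_nU'$-orbits, of dimension $d_{m-1}+e+nm$.

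Hence (5.1), at the points of $Z$, says that $i_Z^!\mathcal F$ lies in perverse degrees $\ge-e$ for $\mathcal C_m$, and $\ge-e-nm$ for $\mathcal C_{m-1}$. Both $A_n$ and $J_m^R$ commute with $i_Z^!$. On $Z$, the functor $A_n[-nm]$ is t-exact and its right adjoint is left t-exact. So $J_m^R$ is left t-exact, and $J_m$ is right t-exact. Also, if $\mathcal F\ge0$, then $i_x^!A_n\mathcal F$ lies in degrees $\ge d_{m-1}(x)$ for all large $n$. So $J_m$ is left t-exact.

On hearts, $J_m$ is therefore a Serre quotient, and it sends simple objects to simple objects or zero. A simple object $S$ of the target is the image of any simple subobject of $H^0J_m^RS$. Finally, $\operatorname{Av}_*^{E_1}$ preserves finite objects, as one sees on $!$-stalks. By (5.2), so does $J_m^R$. ∎

Let $\mathrm{Gr}^d$ be the variety of lattices $L\subset\mathbf O^N$ of colength $d$. The group $H_{N-1}^+$ is the stabilizer of $\mathbf e_N$ in $GL_N(\mathbf O)$. It preserves the map
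$$\pi:\mathrm{Gr}^d\to(\mathcal N\times V)/G,\qquad L\mapsto(\mathbf O^N/L,\ t,\ \mathbf e_N).$$
The associated $G$-torsor is the open set of tuples $(X,w_1,\dots,w_{N-1},v)\in\mathcal N\times V^N$ whose vectors generate $V$ under $X$. So $\pi$ is smooth, with connected fibres over its open image. The determinant bundle is pulled back from $\det^{\pm1}$. We choose the sign of the twist in $\mathcal A_d$ accordingly, which does not affect $S_q$.

Define
$$\Phi=J_{M+1}\cdots J_{N-1}\,\pi^*[\dim\pi]:\ D^b(\mathcal A_d)\to\mathcal G_\kappa(M|N).$$

The elements $\operatorname{diag}(t^\ell I_M,I_{N-M})$ and $t^\ell I_N$ normalize $(H_M,\psi)$. Their lifts to the determinant bundle commute with $g\in GL_M(\mathbf O)$ up to $\det g(0)^{\pm\ell}$, and $\ell\kappa\in\mathbb Z$. After a shift, they therefore define t-exact autoequivalences of $\mathcal G_\kappa(M|N)$. These add
$$\varpi_1=(\ell,\dots,\ell;\,0,\dots,0),\qquad\varpi_2=(0,\dots,0;\,\ell,\dots,\ell)$$
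to the label of $\mathrm{IC}_\nu$. We call products of their powers *translations*.

**Proposition 5.2.**

(a) *$\Phi$ is t-exact. It identifies $\mathcal A_d/\ker\Phi$ with a full subcategory $\mathcal P^{\rm pol}_d\subset\mathcal P_M$ closed under subquotients.*

(b) *Every morphism of $\mathcal G_\kappa(M|N)$ on one component of $\mathrm{Gr}$ has a translate isomorphic to $\Phi(\alpha)$, for some $d$ and some morphism $\alpha$ of $D^b(\mathcal A_d)$.*

*Proof.* (a) Open restriction is a Serre quotient. Shifted pullback along a smooth surjection with connected fibres is fully faithful on perverse sheaves, with image closed under subquotients [BBD, 4.2.5–4.2.6]. If a full abelian subcategory $\mathcal B\subset\mathcal E$ is closed under subquotients and $\mathcal S\subset\mathcal E$ is Serre, then $\mathcal B/(\mathcal B\cap\mathcal S)\to\mathcal E/\mathcal S$ is again fully faithful with image closed under subquotients. Now apply Lemma 5.1.

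(b) For large $k$, the group $E_{-k}$ in row $M+1$ acts trivially on $GL_M(\mathbf O)L_\nu$, and it normalizes $(U_M,\psi)$. So every finite object is $E_{-k}$-equivariant for large $k$. After translation by a multiple of $\varpi_1$, our morphism lies in $\mathcal C_M^+$.

The functors $J_m^R$ lift it to a morphism of finite objects of $\mathcal C_{N-1}^+$. These have finite-dimensional support. Translation by $\varpi_2$ commutes with the $J_m$, so we may assume that the support lies in $\mathrm{Gr}^d\cap\{L\subset t\mathbf O^N\}$.

This set is the preimage under $\pi$ of the locally closed substack where $\dim\operatorname{coker}X=N$ and $v\notin XV$. Over that substack, $H_{N-1}^+$ acts transitively on the fibres of $\pi$. Its stabilizers are trivial modulo $t$, hence pro-unipotent. So $\pi^*$ is an equivalence of equivariant derived categories there. Extend by zero and use Proposition 2.1(c). ∎

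## 6. Comparing the two quotients

**Proposition 6.1.** *The functors $\Phi$ and $W$ have the same kernel on $\mathcal A_d$. If $\Phi\mathcal F=\mathrm{IC}_\nu$, then $W\mathcal F$ has highest weight $\nu$.*

*Proof.* **Step 1: reduction to Euler functions.** Each $J_m$ is a colimit of shifted $*$-averages. So base change gives, up to a shift depending only on $d$,
$$i_L^!\Phi\mathcal F=R\Gamma(S_L,\ a^!\mathcal F\otimes\psi^!\exp).$$
Here $S_L=\{L'\in U_M\cdot\mathbf O^N: L'\supset L\}$ and $a(L')=(L'/L,t,\mathbf e_N)$. Let $\phi(\mathcal F)(\nu)$ be the Euler characteristic of this complex at $L=L_\nu$.

Tensoring a regular holonomic complex with $\psi^!\exp$ changes its Euler characteristic by subtracting that of a generic fibre of $\psi$. This is the index formula on $\mathbb A^1$, applied to the direct image. So $\phi(\mathcal F)$ depends linearly on $\chi(\mathcal F)$, independently of $\kappa$. In the notation of Proposition 4.1,
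$$\phi(\mathcal F)=\sum c_{\gamma\eta}\,\phi(\mathcal K_{\gamma,\eta}),$$
where the right side is computed with $\kappa=0$.

If $\gamma_1>N$ or $\eta_1>M$, then $e_\gamma(x)e_\eta(y)=0$. Otherwise its greatest exponent is $\nu(\gamma,\eta)=(\eta^t,\gamma^t)$, with the transposed partitions written in increasing order.

*Claim.* The function $\phi(\mathcal K_{\gamma,\eta})$ vanishes in the first case. In the second case its support has greatest element $\nu(\gamma,\eta)$.

**Step 2: invariants of orbits.** Let $L$ lie in the orbit of $L_\nu$. An initial sum of $\nu$ containing exactly $\theta_1,\dots,\theta_i$ is the least valuation of the $i\times i$ minors of a basis of $L$ in the following rows:

* any $i$ of the first $M$ rows, if the sum ends with $\lambda_i$;
* row $M+1$ and any $i-1$ earlier rows, if it ends with $\theta_i$ and $i\le M+1$;
* the first $i$ rows, if $i>M+1$.

Indeed, these valuations are $H_M$-invariant, and one reads them off the basis $b_i$. By semicontinuity, $\mathrm{IC}_\nu$ is supported on weights $\le\nu$. So the Euler functions of the $\mathrm{IC}_\nu$ are linearly independent, and $\Phi\mathcal F=0$ if and only if $\phi(\mathcal F)=0$.

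**Step 3: the claim for $\gamma=\varnothing$.** Here we integrate over flags of type $\eta$ in $L'/L_\nu$, subject to $\mathbf e_N\in L_\nu$. This condition gives $\theta_N\le0$, while $L_\nu\subset L'$ gives $\theta_1\ge0$. So $\theta=0$, and $L_\nu=t^\lambda\mathbf O^M\oplus\mathbf O^{N-M}$ with $\lambda\ge0$.

Now $S_{L_\nu}$ is the affine space $\operatorname{Hom}_{\mathbf O}(\mathbf O^M/t^\lambda,(\mathbf F/\mathbf O)^{N-M-1})$. On it $\psi=0$ and $L'/L_\nu=\mathbf O^M/t^\lambda$. So, up to sign, we get the Euler characteristic of the variety of flags of type $\eta$ in $\mathbf O^M/t^\lambda$ whose subquotients are killed by $t$. This variety is empty unless $\eta_1\le M$ and $\lambda\le\eta^t$ in dominance order. It is a point if $\lambda=\eta^t$.

**Step 4: the claim in general.** Let $\mathsf h_k$ be the Hecke operator on $\mathcal G_0(M|N)$ that integrates over lattices $L_1$ with $L\subset L_1\subset t^{-1}L$ and $\dim L_1/L=k$. It is zero for $k>N$. By base change, up to shift,
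$$\Phi\mathcal K_{\gamma,\eta}=\mathsf h_{\gamma_1}\cdots\mathsf h_{\gamma_r}\Phi\mathcal K_{\varnothing,\eta}.$$
The Grothendieck group of $\mathcal G_0(M|N)$ has a basis of $*$-extensions $\nabla_\nu$, whose Euler functions are delta functions up to sign. Let $\omega_k$ have $\lambda=0$ and $\theta=(0^{N-k},1^k)$. It suffices to prove
$$[\mathsf h_k\nabla_\nu]=\pm[\nabla_{\nu+\omega_k}]+\text{lower terms}.$$

For $L\subset L_1$ as above, $\bigwedge^iL\subset t^{\max(0,\,i-N+k)}\bigwedge^iL_1$. By Step 2, only weights $\le\nu+\omega_k$ occur.

It remains to show that for $L=L_{\nu+\omega_k}$, the only $L_1$ in the orbit of $L_\nu$ is $L_\nu$ itself. This is clear for $k=N$. Otherwise put $i=N-k$, and let $w$ be the initial sum ending with $\theta_i$, which is the same for $\nu$ and $\nu+\omega_k$. Let $\mu$ be the minor in rows $1,\dots,i-1,M+1$ if $i\le M+1$, and in rows $1,\dots,i$ otherwise.

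The form $t^{-w}\mu$ is integral on $\bigwedge^iL_1$. On $\bigwedge^i(L/tL)$ it induces $\pm b_1^*\wedge\dots\wedge b_i^*$, because the $\theta$-coordinates of $\nu+\omega_k$ increase strictly after position $i$. Integrality implies that contraction with any vector of $tL_1/tL$ kills this form. So the $k$-dimensional space $tL_1/tL$ is spanned by $b_{i+1},\dots,b_N$, and $L_1=L_\nu$. This proves the claim.

**Step 5: conclusion.** By the claim and Proposition 4.1, the supports of $\phi(\mathcal F)$ and $\operatorname{ch}W\mathcal F$ have the same maximal elements. These are the maximal $\nu(\gamma,\eta)$ with $c_{\gamma\eta}\ne0$, $\gamma_1\le N$ and $\eta_1\le M$. Both assertions now follow from Step 2. ∎

## 7. Proof of Theorem A for M < N

Write $\mathcal P=\mathcal P_M$ and $\mathcal R=\operatorname{Rep}_qGL(M|N)$. By the presentation of $S_q$ in [DLZ, §§4–5], the $S_q(M|N,d)$-modules are exactly the objects of $\mathcal R$ whose weights are nonnegative with total $d$. They form a Serre subcategory $\mathcal R^{\rm pol}_d$. Theorem B and Propositions 5.2(a) and 6.1 give equivalences
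$$\mathcal P_d^{\rm pol}\simeq\mathcal R_d^{\rm pol}\tag{7.1}$$
taking $\mathrm{IC}_\nu$ to a simple module of highest weight $\nu$.

The weights $\varpi_1,\varpi_2$ pair to zero with all even coroots, and $[\ell]_q=0$. So they are the weights of one-dimensional modules. Tensoring with these defines translations of $\mathcal R$.

Both categories split according to the degree $|\nu|$, and we fix one degree. Every object of $\mathcal R$ has a polynomial translate. So does every object of $\mathcal P$, by Proposition 5.2(b) and t-exactness. Applying this to sums of two simple objects and using (7.1), we see that the simple objects of $\mathcal R$ are classified by their highest weights, and that these are exactly the relevant weights.

**Finite sets of simple objects.** Write $\mathcal P$ and $\mathcal R$ as categories of finite-dimensional comodules over pointed coalgebras $C$ and $C'$. Let $\Sigma$ be a finite set of relevant weights. Let $C_\Sigma$ and $C'_\Sigma$ be the subcoalgebras corresponding to the Serre subcategories generated by $\Sigma$.

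Let $z$ be a translation making all $\mathrm{IC}_\nu$ with $\nu\in\Sigma$ polynomial. The $C_\Sigma$-comodules that $z$ makes polynomial are closed under sums and subquotients. So they are the comodules over a subcoalgebra $C^z_\Sigma$. Since $\mathcal R^{\rm pol}_d$ is Serre, (7.1) gives $C^z_\Sigma\cong C'_\Sigma$, preserving labels. This coalgebra is finite-dimensional because $S_q(M|N,d)$ is.

Thus all $C_\Sigma^z$ have the same finite dimension. Every finite-dimensional subcoalgebra of $C_\Sigma$ lies in one of them, since every object has a polynomial translate. Therefore $C_\Sigma=C^z_\Sigma\cong C'_\Sigma$.

**Passing to the limit.** Exhaust the relevant weights by finite sets $\Sigma_1\subset\Sigma_2\subset\cdots$. The label-preserving isomorphisms $C_{\Sigma_n}\to C'_{\Sigma_n}$ form a nonempty torsor $\mathrm{Iso}_n$ under a linear algebraic group. They restrict to isomorphisms for smaller $n$.

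The images of $\mathrm{Iso}_k$ in $\mathrm{Iso}_n$, for $k\ge n$, form a decreasing sequence of cosets of closed subgroups. Such a sequence stabilizes. By the Mittag-Leffler criterion, $\varprojlim\mathrm{Iso}_n$ is nonempty. Hence $\mathcal P\simeq\mathcal R$, preserving labels.

**Derived categories.** Let $\mathcal F,\mathcal F'\in\mathcal P$. By Proposition 5.2(b), a translate of any morphism $\mathcal F\to\mathcal F'[i]$ comes from $D^b(\mathcal A_d)$. As $\Phi$ is t-exact, it factors through the realization functor $D^b(\mathcal P)\to\mathcal G_\kappa(M|N)$. So every such morphism is a Yoneda class. By [BBD, 3.1.16], the realization functor is an equivalence. ∎

## 8. The case M = N

Following [BFGT], $\mathcal G_\kappa(N|N)$ is the category of twisted $GL_N(\mathbf O)$-equivariant complexes on $\mathrm{Gr}\times\mathbf F^N$. Precisely, it is the colimit of the bounded holonomic equivariant derived categories of $Z\times t^{-a}\mathbf O^N/t^b\mathbf O^N$, with $Z$ a finite union of Schubert varieties. The transition functors are closed direct images and shifted smooth pullbacks.

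The orbits with $v\ne0$ are represented by
$$L=\bigoplus t^{\lambda_i+\theta_i}\mathbf O\mathbf e_i,\qquad v=\sum t^{\lambda_i}\mathbf e_i,$$
with $\nu=(\lambda,\theta)$ dominant [FGT]. The relevant ones label the simple objects. We order weights by the initial sums of $\lambda_1,\theta_1,\dots,\lambda_N,\theta_N$.

Let $\Phi$ be the shifted pullback along $(L,v)\mapsto(\mathbf O^N/L,t,v)$ on $\mathrm{Gr}^d\times(\mathbf O/t^d)^N$. This map is smooth with connected fibres, so Proposition 5.2(a) holds.

The translations by $\varpi_1$ and $\varpi_2$ are $(L,v)\mapsto(t^\ell L,t^\ell v)$ and $(L,v)\mapsto(t^\ell L,v)$. Using the first, move any given morphism to the locus $v\in\mathbf O^N$. It then depends only on $v$ modulo some $t^b$ with $b\ge1$. Using the second, arrange that $L\subset t^b\mathbf O^N$. The morphism now depends only on $v$ modulo $L$, and it descends to $(\mathcal N\times V)/G$ as in Proposition 5.2(b).

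In Proposition 6.1 there is now no exponential, so we can integrate Euler functions directly. The initial sums are the valuations of $\bigwedge^iL$ and $v\wedge\bigwedge^iL$, which gives Step 2. In Step 3, the condition $v\in L$ says that $\theta\le0$, and a flag exists only if $\eta_1\le N$ and $\lambda+\theta\le\eta^t$. Hence $\nu\le(\lambda+\theta,0)\le(\eta^t,0)$, with a unique flag at $(\eta^t,0)$. Step 4 uses the minor in the first $N-k$ rows.

Section 7 now applies without change, and Theorem A is proved. ∎
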